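# Global Schrödinger maps with small $\dot B^{d/2}_{2,\infty}$ data: a universal threshold, rough data, and self-similar solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ and for every compact Kähler target, we prove that the Schrödinger map flow is globally well posed for data small in $\dot B^{d/2}_{2,\infty}$. Earlier results required the smallness to depend on the $\dot H^{d/2}$ norm. Our threshold does not, and that norm may be infinite. The flow is Lipschitz in $L^2$, uniformly in time. As an application we construct self-similar solutions with no equivariance assumption.

## 1. Results

Let $(N,J)$ be a compact Kähler manifold of complex dimension $q$, isometrically embedded in $\mathbb R^n$. Let $\pi(y)$ be the orthogonal projection onto $T_yN$, and let $\mathcal J=J\pi$, an antisymmetric matrix. A Schrödinger map $\phi:\mathbb R\times\mathbb R^d\to N$ solves
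$$\partial_t\phi=\mathcal J(\phi)\Delta\phi,\qquad \phi(0)=\phi_0. \tag{1.1}$$
For $N=S^2$ this is $\partial_t\phi=\phi\times\Delta\phi$. For $Q\in N$, let $H_Q^\infty$ be the set of maps into $N$ with $\phi_0-Q\in\bigcap_\sigma H^\sigma$. With $P_k$ the Littlewood–Paley projections, write
$$\|f\|_*=\|f\|_{\dot B^{d/2}_{2,\infty}}=\sup_{k\in\mathbb Z}2^{kd/2}\|P_kf\|_{2}.$$

### Previous results

For $N=S^2$, global well-posedness for small $\dot B^{d/2}_{2,1}$ data in $d\ge3$ is due to Ionescu–Kenig [IK] and Bejenaru [B]. Small $\dot H^{d/2}$ data were treated by Bejenaru–Ionescu–Kenig [BIK] for $d\ge4$ and by Bejenaru–Ionescu–Kenig–Tataru [BIKT] for $d\ge2$. Li [L] extended this to compact Kähler targets.

The best previous results in the norm $\|\cdot\|_*$ that I know give global regularity for $\phi_0\in H^\infty_Q$ under the condition
$$\|\phi_0\|_*\le\epsilon\big(\|\phi_0\|_{\dot H^{d/2}}\big). \tag{1.2}$$
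They are due to:

- Smith [S] for $d=2$, $N=S^2$ and subthreshold energy (see also Dodson–Smith [DS]);
- Dodson [D2] for $d\ge3$ and $N=S^2$;
- Dodson–Marzuola [DM] for $d=2$ and compact Kähler $N$.

Self-similar solutions in $d\ge2$, and small-data theories containing them, are known in equivariant classes; see Germain–Shatah–Zeng [GSZ] and Fennell [F].

### New results

We remove the dependence on the Sobolev norm in (1.2), for all $d\ge2$ and all $N$. Fix any sufficiently large integer $M\ge M_0(d)$. All constants below depend only on $d,N,M$.

**Theorem 1.** Let $d\ge2$. There are $\epsilon_0,C>0$ such that every $\phi_0\in H_Q^\infty$ with $\|\phi_0\|_*\le\epsilon_0$ has a unique global solution $\phi\in C(\mathbb R;H_Q^\infty)$. For $1\le\sigma\le M$,
$$\sup_t\,2^{k\sigma}\|P_k\phi(t)\|_2\le C\sum_j2^{-|j-k|/10}\,2^{j\sigma}\|P_j\phi_0\|_2. \tag{1.3}$$
In particular, each $\dot B^\sigma_{2,r}$ norm, $1\le r\le\infty$, stays bounded by a constant times its initial value. Two such solutions satisfy
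$$\sup_t\|\phi(t)-\phi'(t)\|_2\le C\|\phi_0-\phi_0'\|_2. \tag{1.4}$$

The next theorem assumes neither smoothness nor a limit at spatial infinity. Call a datum *regular* if its $\dot B^\sigma_{2,\infty}$ norm is finite for every $\sigma\ge d/2$. Call a solution *regular* if it lies in $C(\mathbb R;C^3_{\rm loc})$ and is bounded in $\dot B^M_{2,\infty}$.

**Theorem 2.** There are $0<\epsilon_2<\epsilon_1$ such that the following hold.

(a) Each regular datum with $\|\phi_0\|_*\le\epsilon_1$ has a unique regular solution.

(b) Let $\phi_0:\mathbb R^d\to N$ be measurable with $\|\phi_0\|_*\le\epsilon_2$. There are data $\phi_0^j$ as in (a) with $\|\phi_0^j-\phi_0\|_2\to0$. For every such sequence, the solutions converge in the $L^\infty_tL^2_x$ distance to the same map $\phi=S\phi_0\in C(\mathbb R;L^2_{\rm loc})$.

(c) This map has $\nabla\phi\in L^2_{\rm loc}(\mathbb R^{1+d})$ and solves (1.1) in the weak form
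$$\partial_t\phi=\sum_{\beta=1}^d\Big[\partial_\beta\big(\mathcal J(\phi)\partial_\beta\phi\big)-\partial_\beta\big(\mathcal J(\phi)\big)\partial_\beta\phi\Big]. \tag{1.5}$$
It satisfies $\sup_t\|\phi(t)\|_*\le C\|\phi_0\|_*$, and (1.4) holds for any two such maps.

(d) For $1\le\sigma\le M$, the restriction of $S$ to data in $Q+H^\sigma$ is continuous into $Q+C_b(\mathbb R;H^\sigma)$.

**Corollary 3.** Let $f:S^{d-1}\to N$ be sufficiently close to a constant in $C^d$, and let $\phi_0(x)=f(x/|x|)$. Then $\phi=S\phi_0$ exists and $\phi(\lambda^2t,\lambda x)=\phi(t,x)$ for all $\lambda>0$. Unless $f$ is constant, $\|\phi_0\|_{\dot H^{d/2}}=\infty$.

Uniqueness of rough solutions is asserted only in the sense of (b). Stability is measured in $L^2$, whereas [BIKT] uses $\dot H^{d/2-1}$. Smallness cannot be dropped in general, because of blow-up for $d=2$ [MRR].

### Method

In a suitable frame, $\nabla\phi$ solves a magnetic Schrödinger equation. Each lower dyadic scale can contribute $O(\|\phi_0\|_*^2)$ to the magnetic term, and these contributions need not be summable. The main new tool is an $L^4$ estimate for such potentials (Proposition 5). We prove it by decomposing the density matrix $u(x)\otimes\bar u(y)$ in frequency along the diagonal. Each piece interacts mainly with one scale of the potential.

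The following ideas are borrowed.

- Deriving bilinear estimates from conservation laws is due to Planchon–Vega [PV], and to Dodson [D1, D2] for this equation. Lemma 4 is a variant of the div-curl method of Zhou and collaborators [WZ, ZZ].
- Our frame imitates Tao's caloric gauge [T2, BIKT]. We replace the heat flow by frequency truncation, in the spirit of [T1, Ta].
- Frequency envelopes are from [T1]. Proving stability along paths of data follows [Ta, BIKT].

Apart from standard harmonic analysis, we use two published results.

**Local theory** [DW, Mc]. There is an integer $\sigma_0(d)$ such that each $\phi_0\in H_Q^\infty$ has a unique solution in $C([-T,T];H^\infty_Q)$, where $T>0$ depends only on an upper bound for $\|\phi_0-Q\|_{H^{\sigma_0}}$. We take $M_0=\max(\sigma_0,d+5)$.

**Christ–Kiselev lemma** [CK]. If $F\mapsto\int_I\mathcal K(t,t')F(t')\,dt'$ is bounded from $L^2(I;X)$ to $L^4(I;Y)$, with $X,Y$ Banach spaces, then the operator obtained by restricting to $t'<t$ is bounded, with at most a constant multiple of the same norm.

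## 2. Preliminaries

Let $\varphi$ be smooth, radial and nonincreasing, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. For real $s$, let $P_{\le s}$ have symbol $\varphi_s=\varphi(2^{-s}\cdot)$. Put
$$P_{>s}=1-P_{\le s},\qquad P_k=P_{\le k}-P_{\le k-1},\qquad\tilde P_k=P_{k-1}+P_k+P_{k+1}.$$
Set $\gamma=(d-2)/2$, $\delta=1/100$ and $I=[0,T]$. Negative times are handled by replacing $J$ with $-J$. Implicit constants never depend on $T$ or on the small parameter $\epsilon$ of Sections 4 and 5.

**Local averages.** Let $K_k(x)=c\,2^{kd}(1+|2^kx|^2)^{-d/2-\delta}$, normalized to have integral $1$, and define
$$\langle f\rangle_k=(K_k*|f|^2)^{1/2}.$$
At each point this is a norm in $f$. It satisfies
$$\|\langle f\rangle_k\|_2=\|f\|_2,\qquad\|\langle f\rangle_k\|_r\le\|f\|_r\ \ (r\ge2),\qquad\|\langle f\rangle_k\|_\infty\lesssim2^{kd/2}\|f\|_2, \tag{2.1}$$
$$\langle\langle f\rangle_j\rangle_k\approx\langle f\rangle_{\min(j,k)}\le2^{\delta(j-k)_+}\langle f\rangle_j, \tag{2.2}$$
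$$\langle f\rangle_k(x+y)\lesssim(1+2^k|y|)^d\langle f\rangle_k(x),\qquad|\nabla\langle f\rangle_k^2|\lesssim2^k\langle f\rangle_k^2. \tag{2.3}$$
For (2.2), note that $K_k\le2^{2\delta(j-k)}K_j$ and $K_j*K_k\approx K_k$ when $k\le j$. The latter follows by splitting the convolution at $|y|=|x|/2$.

We use two consequences without comment. Convolution with a Schwartz kernel at scale $2^{-m}$ maps $f$ to $O(K_m*|f|)$, hence to $O(\langle f\rangle_m)$. By (2.3), it also preserves pointwise bounds by sums of products of averages $\langle\cdot\rangle_k$ with $k\le m+O(1)$.

**Absorption.** If a bounded nonnegative sequence satisfies $c_k\le c_k'+\kappa\sum_j2^{-|j-k|/5}c_j$ with $\kappa$ small, then iteration gives
$$\|c\|_{\ell^2}\le2\|c'\|_{\ell^2}. \tag{2.4}$$

**Projection to $N$.** Let $\Pi\in C_c^\infty(\mathbb R^n;\mathbb R^n)$ agree with the nearest-point projection near $N$. If $f$ takes values in $N$, then $\|\nabla P_{\le s}f\|_\infty\lesssim2^s\|f\|_*$ and $\|P_{>s}f\|_2\lesssim2^{-sd/2}\|f\|_*$. Averaging $|P_{\le s}f(x)-f(y)|$ over $|y-x|\le2^{-s}$ gives
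$$\operatorname{dist}(P_{\le s}f(x),N)\lesssim\|f\|_*. \tag{2.5}$$

If $\|\nabla^pf_j\|_2\lesssim_p2^{pj}c_j$ for all $p\ge0$, then $\|P_kf_j\|_2\lesssim_p2^{-p(k-j)_+}c_j$. Hence
$$\Big\|\sum_jf_j\Big\|_{\dot B^\sigma_{2,r}}\lesssim_\sigma\|2^{j\sigma}c_j\|_{\ell^r}\qquad(\sigma>0). \tag{2.6}$$
When $\|f\|_\infty\lesssim1$, this applies to $f_j=\Pi(P_{\le j}f)-\Pi(P_{\le j-1}f)$ with $c_j=\|P_jf\|_2$. Since $\nabla\Pi(P_{\le j}f)\to0$ uniformly as $j\to-\infty$, we obtain
$$\|\Pi(f)\|_{\dot B^\sigma_{2,r}}\lesssim_\sigma\|f\|_{\dot B^\sigma_{2,r}}. \tag{2.7}$$

## 3. Linear estimates

For a $d$-tuple $B(t,x)$ of skew-Hermitian $q\times q$ matrices, define the symmetric operator
$$T_Bu=B\cdot\nabla u+\nabla\cdot(Bu).$$
We will choose a small $\rho>0$, and then a small $\eta>0$. Given $\xi_0$ with $2^{k-1}\le|\xi_0|\le2^{k+1}$, put $\omega=\xi_0/|\xi_0|$, and let $\chi$ be the multiplier with symbol $\varphi((\xi-\xi_0)/(\rho2^k))$.

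A **$k$-beam** is a Lipschitz map $u:I\to L^2(\mathbb R^d;\mathbb C^q)$, with Fourier support in $|\xi-\xi_0|\le2\rho2^k$, that solves
$$(\mathrm i\partial_t+\Delta+\chi T_B\chi)u=f,\qquad\|B\|_{L^\infty_{t,x}}\le\eta2^k. \tag{3.1}$$
Put
$$\mathfrak m(u)^2=\|u(0)\|_2^2+2\iint|u||f|.$$
Then $\|u\|_{L^\infty L^2}\le\mathfrak m(u)$.

A **$k$-front** is a Lipschitz function $a:I\times\mathbb R\to[0,1]$ such that
$$\partial_ra\ge0,\qquad|\partial_ta|\le2^{k-1}\partial_ra+b(t),\qquad\|b\|_{L^1(I)}\le1.$$
Averages of translates in $r$ of a $k$-front are $k$-fronts. Let $\mathcal M_k$ be the set of countable convex combinations of functions $\partial_ra$, with $a$ a $k$-front.

**Lemma 4.** There is a constant $C_0$ such that the following hold. Let $u$ be a $k$-beam and $v$ an $l$-beam, possibly with different potentials, where $l\le k-C_0$.

(a) For every $\mu\in\mathcal M_k$, we have $2^k\iint\mu(t,x\cdot\omega)|u|^2\lesssim\mathfrak m(u)^2$.

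(b) If $v\ne0$, then $a(t,r)=\mathfrak m(v)^{-2}\int_{x\cdot\omega'<r}\langle v\rangle_l^2\,dx$ is a $k$-front for every unit vector $\omega'$.

(c) $\|\langle u\rangle_k\langle v\rangle_l\|_{L^2_{t,x}}^2\lesssim2^{l(d-1)-k}\,\mathfrak m(u)^2\mathfrak m(v)^2$.

*Proof.* First consider a $0$-beam $u$. There is a Schwartz function $G$, with bounds depending only on $d,\rho$, such that
$$\chi T_B\chi u(x)=\iint G(\tau,\tau')\cdot B(x-\tau)\,u(x-\tau')\,d\tau\,d\tau'. \tag{3.2}$$
Also, $\nabla u-\mathrm i\xi_0u$ is the convolution of $u$ with a Schwartz kernel of $L^1$ norm at most $C_d\rho$.

For real, bounded, Lipschitz $\vartheta(t,x)$, the equation gives
$$\frac d{dt}\int\vartheta|u|^2=\int\Big[\partial_t\vartheta\,|u|^2+2\nabla\vartheta\cdot\operatorname{Im}(\bar u\nabla u)+2\vartheta\operatorname{Im}(\bar uf)\Big]+\big(\mathrm i[\vartheta,\chi T_B\chi]u,u\big).$$
In the commutator, use (3.2), the bound $|\vartheta(x)-\vartheta(x-\tau')|\le|\tau'|\int_0^1|\nabla\vartheta|(x-\theta\tau')\,d\theta$, and $2|u(x)||u(x')|\le|u(x)|^2+|u(x')|^2$. This yields
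$$\frac d{dt}\int\vartheta|u|^2=\int(\partial_t\vartheta+2\xi_0\cdot\nabla\vartheta)|u|^2+2\int\vartheta\operatorname{Im}(\bar uf)+\mathcal E, \tag{3.3}$$
$$|\mathcal E|\le(C_d\rho+C_\rho\eta)\iint|\nabla\vartheta|(x+\tau)\,|u(x)|^2\,dx\,d\varsigma(\tau).$$
Here $\varsigma$ is a probability measure, independent of $t$, with second moment $O_\rho(1)$. Choose $\rho$ and $\eta$ so that the prefactor is at most $1/4$.

(a) Rescale to $k=0$. It suffices to take $\mu=\partial_ra$. The quantity
$$Z=\sup_{r_0}\iint\mu(t,x\cdot\omega+r_0)|u|^2$$
is finite. For $\vartheta=a(t,x\cdot\omega+r_0)$ we have $\partial_t\vartheta+2\xi_0\cdot\nabla\vartheta\ge\frac12\partial_ra-b$. Integrating (3.3) gives $\frac12Z\le3\mathfrak m(u)^2+\frac14Z$.

(b) Rescale to $l=0$. Then $\mathfrak m(v)^2a=\int\Theta(r-x\cdot\omega')|v|^2\,dx$, where $\Theta'(r)=c'(1+r^2)^{-1/2-\delta}$. Since $\Theta'(r+r')\lesssim(1+|r'|)^2\Theta'(r)$, (3.3) gives
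$$|\partial_ta|\le C\partial_ra+2\mathfrak m(v)^{-2}\int|v||f|\,dx,$$
where $f$ is the source of $v$. Take $2^{C_0-1}\ge C$.

(c) By (2.3) and (b), $\langle v\rangle_l^2\lesssim2^{l(d-1)}\mathfrak m(v)^2\,\partial_ra(t,x\cdot\omega)$. Apply (a) to the translates of $a$. ∎

**Proposition 5.** Let $u$ be a $k$-beam with $f=0$. Suppose that $B=\sum_{l\le k}B^l$, where the $B^l$ are skew-Hermitian and
$$\|B^l\|_\infty\le\eta2^{l-1},\qquad|B^l|+2^{-l}|\nabla B^l|\le\alpha_l.$$
Suppose also that there are $\mu_l\in\mathcal M_k$ with
$$\|\alpha_l(t)\|_{L^\infty(x\cdot\omega=r)}+2^{l/2}\|\alpha_l(t)\|_{L^{2d-2}(x\cdot\omega=r)}\le\eta\,\mu_l(t,r). \tag{3.4}$$
If $\eta$ is small enough, then $\|u\|_{L^4_{t,x}}\lesssim2^{k\gamma/2}\|u(0)\|_2$.

No summability in $l$ is assumed in (3.4).

*Proof.* Rescale to $k=0$ and normalize $\|u(0)\|_2=1$.

**Step 1: the density matrix.** Write $\mathcal B=\chi T_B\chi$. The function $w(t,x,y)=u(t,x)\otimes\bar u(t,y)$ solves $\mathcal Lw=0$, where
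$$\mathcal L=\mathrm i\partial_t+(\Delta_x+\mathcal B_x)-(\Delta_y+\overline{\mathcal B}_y).$$
Define
$$\|z\|_Y^2=\|z\|_{L^\infty L^2}^2+\sup_{\mu,\mu'\in\mathcal M_0}\iiint\big(\mu(t,x\cdot\omega)+\mu'(t,y\cdot\omega)\big)|z|^2,$$
$$\|F\|_{Y'}=\sup_{\|z\|_Y\le1}\iiint|F||z|.$$
Both norms are invariant under translations in $x$ and in $y$.

Suppose $z$ is Lipschitz into $L^2$, with $x$-frequency within $2\rho$ of $\xi_0$ and $y$-frequency within $2\rho$ of $-\xi_0$. The proof of Lemma 4(a) applies to $z$ in the variable $x$, because the $y$-part of $\mathcal L$ is symmetric and commutes with functions of $(t,x)$. After conjugation it also applies in $y$. Thus
$$\|z\|_Y^2\lesssim\|z(0)\|_2^2+\iiint|z||\mathcal Lz|. \tag{3.5}$$
In particular, $\|w\|_Y\lesssim1$.

**Step 2: square summability.** Use coordinates $(x,\tau)$ with $\tau=x-y$. For the rest of the proof, Littlewood–Paley multipliers act in $x$ at fixed $\tau$, with frequency variable $\zeta$. They are superpositions of simultaneous translations of $x$ and $y$. So they commute with $\Delta_x$ and $\Delta_y$, and are bounded on $Y$ and $Y'$.

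Put $w_j=P_jw$ and $c_j=\|w_j\|_Y\lesssim1$. Using a smooth angular partition, write $\tilde P_m=\sum_\nu\Gamma_{m,\nu}$. Here $\nu$ runs over the $2d$ signed coordinate vectors, and $\nu\cdot\zeta\gtrsim2^m$ on the support of the symbol of $\Gamma_{m,\nu}$. Let $\Gamma_m$ denote any of $P_m,\tilde P_m,\Gamma_{m,\nu}$. We claim that
$$\|[\Gamma_m,B^l(t,x)]w_j\|_{Y'}\lesssim\eta\min\big(2^{l-\max(m,j)},\,2^{(\min(m,j)-l)/4}\big)\,c_j. \tag{3.6}$$

By (3.4), $\iiint\alpha_l|z|^2\le\eta\|z\|_Y^2$. Writing the commutator in terms of its kernel and using $|\nabla B^l|\le2^l\alpha_l$, we get
$$\|[\Gamma_m,B^l]z\|_{Y'}\lesssim\eta2^{l-m}\|z\|_Y.$$
If $j>m+5$, then $[\Gamma_m,B^l]w_j=\Gamma_m[B^l,\tilde P_j]w_j$. Together these prove the first bound in (3.6).

Next suppose $z$ has frequency $|\zeta|\lesssim2^j$. At fixed $t$ and $\tau$, Hölder's and Bernstein's inequalities on a hyperplane give
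$$\int_{x\cdot\omega=r}\alpha_l|z|^2\lesssim2^{j/2}\|\alpha_l\|_{L^{2d-2}(x\cdot\omega=r)}\int_{x\cdot\omega=r}|z|^2.$$
By (3.4) and Cauchy–Schwarz, for any $z'$,
$$\iiint\alpha_l|z||z'|\lesssim\eta2^{(j-l)/4}\|z\|_Y\|z'\|_Y. \tag{3.7}$$
Pair the commutator with a test function $z'$. This gives $(B^lw_j,\Gamma_m^*z')-(B^l\Gamma_mw_j,z')$. Apply (3.7) to the factor of lowest frequency in each term. This proves the second bound in (3.6).

The same argument treats $B^l(t,y)$. By (3.2) and translation invariance, (3.6) also holds with $\chi T_{B^l}\chi$ in place of $B^l$. The sum over $l$ of the minimum in (3.6) is $O(2^{-|m-j|/5})$. Hence
$$\|\mathcal L\Gamma_mw\|_{Y'}\lesssim\eta\,\tilde c_m,\qquad\tilde c_m:=\sum_j2^{-|m-j|/5}c_j. \tag{3.8}$$
Now (3.5) gives $c_m\lesssim\|w_m(0)\|_2+\eta\tilde c_m$. By (2.4),
$$\sum_m\tilde c_m^2\lesssim\sum_m\|w_m(0)\|_2^2\le1. \tag{3.9}$$

**Step 3: a virial estimate.** Let $z=\Gamma_{m,\nu}w$, so that $\|z\|_Y+\|\mathcal Lz\|_{Y'}\lesssim\tilde c_m$. Set
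$$\vartheta=\arctan(2^m\nu\cdot\tau+r),\qquad\vartheta'=\frac1{1+(2^m\nu\cdot\tau+r)^2},\qquad Z=\sup_r\iiint\vartheta'|z|^2<\infty.$$
In $\frac d{dt}\iint\vartheta|z|^2$, the two Laplacians contribute
$$2^{m+1}\iint\vartheta'\operatorname{Im}\big(\bar z\,\nu\cdot(\nabla_x+\nabla_y)z\big)\gtrsim2^{2m}\iint\vartheta'|z|^2,$$
by Plancherel's theorem at fixed $\tau$. After integration in time, the other terms are bounded as follows.

- The boundary terms and the source $\mathcal Lz$ contribute $O(\tilde c_m^2)$.
- For $l\le m$, estimate the commutator of $\vartheta$ with $\chi T_{B^l}\chi$ as in (3.3). It contributes $O(\eta2^{l+m}Z)$.
- For $l>m$, estimate the two terms of that commutator separately, using (3.2) and (3.7). They contribute $O(\eta2^{(m-l)/4}\tilde c_m^2)$.

Summing in $l$ and absorbing $O(\eta2^{2m}Z)$ gives
$$2^{2m}\iiint\frac{|\Gamma_{m,\nu}w|^2}{1+(2^m\nu\cdot\tau)^2}\lesssim\tilde c_m^2. \tag{3.10}$$

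**Step 4: an identity at fixed time.** Let $v$ be a scalar component of $u(t)$, and put $w^\tau(x)=v(x)\bar v(x-\tau)$. This is an entry of $w(t)$. We claim that
$$\|v\|_4^4=\sum_m\int(\check\varphi_m+\check\varphi_{m-1})(\tau)\,(P_mw^\tau,w^\tau)_{L^2_x}\,d\tau, \tag{3.11}$$
where $\check\varphi_m$ is the kernel of $P_{\le m}$. This is a form of the classical self-duality of the radar ambiguity function.

To prove it, define
$$\mathcal Q(\zeta,\zeta')=(2\pi)^{-3d}\int\hat v(\xi+\zeta)\,\hat v(\xi+\zeta')\,\overline{\hat v(\xi)\,\hat v(\xi+\zeta+\zeta')}\,d\xi.$$
This function is integrable and symmetric in $(\zeta,\zeta')$, and $\iint\mathcal Q=\|v\|_4^4$. With $p_m=\varphi_m-\varphi_{m-1}$, Plancherel's theorem gives
$$\int\check\varphi_j(\tau)(P_mw^\tau,w^\tau)\,d\tau=\iint p_m(\zeta)\varphi_j(\zeta')\,\mathcal Q(\zeta,\zeta')\,d\zeta\,d\zeta'.$$
Then (3.11) follows from the symmetry of $\mathcal Q$ and the telescoping identity
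$$1=\sum_m\big[p_m(\zeta)\varphi_m(\zeta')+\varphi_{m-1}(\zeta)p_m(\zeta')\big]\quad\text{a.e.}$$

Since $w^\tau$ has frequency at most $4\rho<1$, only $m\le0$ contribute to (3.11). For these $m$ we have $2^{md}\le2^{2m}$, because $d\ge2$. So for every $\nu$,
$$|\check\varphi_m(\tau)|+|\check\varphi_{m-1}(\tau)|\lesssim\frac{2^{2m}}{1+(2^m\nu\cdot\tau)^2}.$$
Also $0\le(P_mw^\tau,w^\tau)\lesssim\sum_\nu\|\Gamma_{m,\nu}w^\tau\|_2^2$. Integrate (3.11) in time and apply (3.10) and (3.9). This gives $\|u\|_{L^4_{t,x}}^4\lesssim1$. ∎

## 4. The frame

In this section $\phi\in C(I;H_Q^\infty)$ solves (1.1), and $\sup_I\|\phi(t)\|_*\le\epsilon$ with $\epsilon$ small. Define
$$g_k=2^k\langle\tilde P_k\phi\rangle_k,\qquad g_{\le k}=\sum_{i\le k}g_i,\qquad H_l=\sum_i2^{\delta|i-l|}\langle g_i\rangle_l.$$
By (2.1), (2.2) and $d\ge2$,
$$\|g_i\|_{L^2_x}\lesssim\epsilon2^{-i\gamma},\qquad g_i\lesssim\epsilon2^i,\qquad\langle g_i\rangle_l\lesssim\epsilon2^{\min(i,l)}, \tag{4.1}$$
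$$g_{\le l}\lesssim H_l\lesssim\sum_i2^{2\delta|i-l|}g_i. \tag{4.2}$$

By (2.5), $\Phi(s)=\Pi(P_{\le s}\phi)$ takes values in $N$. It tends to $Q$ as $s\to-\infty$ and to $\phi$ as $s\to+\infty$. In both limits $\partial_s\Phi$ decays exponentially, together with all its $(t,x)$ derivatives.

Let $E(s,t,x):\mathbb C^q\to T_\Phi N$ be the parallel transport in $s$ of a fixed unitary frame at $Q$. It solves
$$\partial_sE=\Omega E,\qquad\Omega=[\partial_s\pi(\Phi),\pi(\Phi)]=-\Omega^T.$$
Since $J$ is parallel, $E$ is a complex-linear isometry. Its real transpose is denoted by $E^T$.

For any fixed smooth function $F$, write $F(s)=F(\Phi(s),E(s))$. For $l-1\le s\le l$ and $p\ge0$,
$$|\nabla^p\partial_sF(s)|\lesssim_p2^{(p-1)l}g_l,\qquad|\nabla^{p+1}F(s)|\lesssim_p2^{pl}g_{\le l}. \tag{4.3}$$
Indeed, the chain rule gives $|\nabla^p\Phi|\lesssim2^{pl}$ and $|\nabla^p\partial_s\Phi|+|\nabla^p\Omega|\lesssim2^{(p-1)l}g_l$. Because $\Omega$ is antisymmetric,
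$$\partial_s|\nabla^pE|\lesssim\sum_{p'=1}^p|\nabla^{p'}\Omega||\nabla^{p-p'}E|.$$
Induction on $p$ gives $|\nabla^pE|\lesssim2^{pl}$. The first bound in (4.3) now follows from the chain rule. The second follows by integrating the first from $s=-\infty$.

Let $R$ be the curvature tensor of $N$. Define
$$A_\beta=E^T\partial_\beta E,\qquad A_t=E^T\partial_tE,\qquad A=(A_1,\dots,A_d),$$
$$U=\mathrm iA_t+\sum_\beta A_\beta^2+\sum_\beta E^TR(E\,\cdot\,,\partial_\beta\Phi)\partial_\beta\Phi.$$
The matrices $A_\beta,A_t$ are skew-Hermitian, and $U$ is real-linear. All vanish at $s=-\infty$.

If a tangent field $V$ solves the linearization of (1.1), then in covariant form
$$D_tV=J\sum_\beta\big(D_\beta D_\beta V+R(V,\partial_\beta\phi)\partial_\beta\phi\big).$$
So $v=E(\infty)^TV$ solves
$$\big(\mathrm i\partial_t+\Delta+T_{A(\infty)}+U(\infty)\big)v=0. \tag{4.4}$$
In particular, each $\psi_\beta=E(\infty)^T\partial_\beta\phi$ solves (4.4). Put $\psi=(\psi_1,\dots,\psi_d)$ and $h_k=\langle P_k\psi\rangle_k$.

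**Lemma 6.** The increments $A^l=A(l)-A(l-1)$ and $U^l=U(l)-U(l-1)$ satisfy
$$|\nabla^pA^l|\lesssim_p2^{(p-1)l}g_l\,g_{\le l},\qquad|\nabla^pU^l|\lesssim_p2^{pl}g_lH_l.$$

*Proof.* Let $l-1\le s\le l$. Since $D_sE=0$,
$$\partial_sA_\beta=E^TR(\partial_s\Phi,\partial_\beta\Phi)E,\qquad\partial_sA_t=E^TR(\partial_s\Phi,\partial_t\Phi)E.$$
With (4.3), this gives the bound for $A^l$, and also $|\nabla^pA(s)|\lesssim\epsilon^22^{(p+1)l}$. The Leibniz rule then bounds $\nabla^p\partial_s$ of the last two terms of $U$ by $C2^{pl}g_lg_{\le l}$.

For $A_t$, use $\partial_t\Phi=d\Pi(P_{\le s}\phi)P_{\le s}\partial_t\phi$ and (1.5) to get
$$|\nabla^p\partial_t\Phi|\lesssim2^{pl}\big(2^l\langle\nabla\phi\rangle_l+\langle\nabla\phi\rangle_l^2\big).$$
We have $\langle\nabla\phi\rangle_l\lesssim\sum_i\langle g_i\rangle_l\le H_l$. By Cauchy–Schwarz and (4.1),
$$\langle\nabla\phi\rangle_l^2\lesssim\sum_i2^{\delta|i-l|}\langle g_i\rangle_l^2\lesssim\epsilon2^lH_l.$$
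Thus $|\nabla^p\partial_sA_t|\lesssim2^{pl}g_lH_l$. ∎

Set $\Lambda_{kj}=2^{-(M+1)(k-j)}$ for $j\le k$, and $\Lambda_{kj}=2^{-3(j-k)/4}$ for $j>k$.

**Lemma 7.** Pointwise, $\sum_j\Lambda_{kj}g_j\approx\sum_j\Lambda_{kj}h_j$.

*Proof.* Take $F=(E^T,1-\pi(\Phi))$. This is an isometry from $\mathbb R^n$ into $\mathbb C^q\oplus\mathbb R^n$, and $F(\infty)\nabla\phi=(\psi,0)$. Telescoping $F(j)\nabla P_{\le j}\phi$ gives
$$F(\infty)\nabla\phi=\sum_j\nabla\big(F(j)P_j\phi\big)+\sum_jr_j,$$
$$r_j=\big(F(j)-F(j-1)\big)\nabla P_{\le j-1}\phi-(\nabla F(j))P_j\phi.$$
By (4.3), $|\nabla^pr_j|\lesssim2^{(p-1)j}g_jg_{\le j}$. So $|P_kr_j|\lesssim_p\epsilon2^{-p(k-j)}g_j$ for $j\le k$. For $j>k$, (4.1) gives
$$|P_kr_j|\lesssim2^{-j}\langle g_j\rangle_k\langle g_{\le j}\rangle_k\lesssim\epsilon(1+j-k)2^{k-j}\langle g_j\rangle_k.$$

Now consider $\nabla P_k(F(j)P_j\phi)$.

- If $|j-k|\le3$, it equals $F(k)\nabla P_kP_j\phi+O(\epsilon g_j)$. This is because $|F(j)(y)-F(k)(x)|\lesssim\epsilon(1+2^k|x-y|)$.
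- If $|j-k|>3$, put $m=\max(j,k)$. By Fourier support we may replace $F(j)$ by $P_{>m-5}F(j)=O_p(\epsilon2^{-p(m-j)})$. The term is then $O_p(\epsilon2^{k-j}2^{-p(m-j)}\langle g_j\rangle_k)$.

Sum these bounds, apply $\langle\cdot\rangle_k$, and use (2.2). Since $F(k)$ is an isometry,
$$\big|h_k-\langle\nabla P_k\phi\rangle_k\big|\lesssim\epsilon\sum_j2^{-|j-k|/8}\Lambda_{kj}g_j.$$
We also have $\langle\nabla P_k\phi\rangle_k\lesssim g_k\lesssim\sum_{|j-k|\le1}\langle\nabla P_j\phi\rangle_j$. Multiply by $\Lambda_{ik}$, sum in $k$, and use $\Lambda_{ik}\Lambda_{kj}\le\Lambda_{ij}$. The total error is $O(\epsilon\sum_j\Lambda_{ij}g_j)$. This is finite, so it can be absorbed. ∎

## 5. The a priori estimate

Define
$$W_k=\sum_l2^{|k-l|/4}g_l,\qquad\|f\|_{X_k}=\|f\|_{L^\infty L^2}+\epsilon^{-1}\|W_kf\|_{L^2_{t,x}}.$$
Then $W_k\le2^{|j-k|/4}W_j$. By Lemma 7, $W_k\approx\sum_l2^{|k-l|/4}h_l$. Since $\phi\in C(I;H_Q^\infty)$, we also have the qualitative bounds
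$$\|W_k\|_{L^\infty_t(L^2\cap L^\infty)}\le C_\phi2^{|k|/4},\qquad\|g_k\|_{L^\infty L^2}\le C_\phi\min(2^k,2^{-(M+1)k}). \tag{5.1}$$

Call a positive sequence $(b_k)$ *admissible* if $2^{-M}\le b_{k+1}/b_k\le2^{1/10}$. For example, $2^{-k\gamma}$ is admissible. For admissible $b$ we have $\sum_j\Lambda_{kj}2^{|j-k|/4}b_j\lesssim b_k$. So Lemma 7 and (5.1) give
$$\mathcal N_b:=\sup_k\frac{\|h_k\|_{X_k}}{b_k}\approx\sup_k\frac{\|g_k\|_{X_k}}{b_k}<\infty. \tag{5.2}$$
The same comparison holds for $L^2_x$ norms at a fixed time.

**Proposition 8.** For sufficiently small $\epsilon$, assume
$$\sup_I\|\phi(t)\|_*\le\epsilon,\qquad\sup_k2^{k\gamma}\|W_kg_k\|_{L^2(I\times\mathbb R^d)}\le\epsilon^2. \tag{5.3}$$

(a) If $b$ is admissible and $2^k\|P_k\phi_0\|_2\le b_k$ for all $k$, then $\|g_k\|_{X_k}\lesssim b_k$.

(b) Every solution $v\in L^\infty(I;H^1)$ of (4.4) satisfies $\|v\|_{L^\infty L^2}\lesssim\|v(0)\|_2$.

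(c) For every unit ball $D$, we have $\|\nabla P_k\phi\|_{L^2(I\times D)}\lesssim\epsilon2^{-k(d-1)/2}$.

*Proof.* By (5.2) and (5.3),
$$\|g_k\|_{X_k}+\|h_k\|_{X_k}\lesssim\epsilon2^{-k\gamma}. \tag{5.4}$$

**Step 1: the potential seen at frequency $2^k$.** Fix $k$ and let $l\le k$. Lemma 7 gives $g_{\le l}\lesssim\sum_i2^{-\frac34(i-l)_+}h_i$, and (2.3) gives $g_{\le l}\lesssim\langle g_{\le l}\rangle_l$. By Cauchy–Schwarz,
$$2^{-l}g_{\le l}^2\lesssim2^{-l}\sum_i\lambda_{li}\langle h_i\rangle_l^2,\qquad\lambda_{li}=\begin{cases}2^{(l-i)/4},&i\le l,\\2^{-5(i-l)/4},&i>l.\end{cases}$$
Write the right side as $\alpha_l+\alpha_l'$, where $\alpha_l$ contains the terms with $i\le k-C_0$. Define
$$B^l=\frac{\alpha_l}{\alpha_l+\alpha_l'}A^l,\qquad B=\sum_{l\le k}B^l.$$
The denominator vanishes only if $\phi(t)$ is constant, and then we set $B^l=0$. By Lemma 6 and the gradient bound in (2.3),
$$\|B^l\|_\infty\lesssim\epsilon^22^l,\qquad|B^l|+2^{-l}|\nabla B^l|\lesssim\alpha_l,\qquad|A^l-B^l|\lesssim\alpha_l'. \tag{5.5}$$
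By (2.2),
$$2^k|A(k)-B|\lesssim\sum_{i>k-C_0}\sum_{l\le k}2^{k-l}2^{-(5/4-2\delta)(i-l)}h_i^2\lesssim\sum_{i>k-C_0}h_i^2\lesssim W_k^2. \tag{5.6}$$

**Step 2: the source terms.** Multiply the symbol of $P_k$ by a smooth partition of unity to write $P_k=\sum_\nu P_{k,\nu}$. There are $O(1)$ terms, and each symbol is supported in a ball $|\xi-\xi_0|\le\rho2^k$ as in Section 3. Thus $\chi P_{k,\nu}=P_{k,\nu}$.

Let $v$ be as in (b), and put $v_j=P_jv$. Then $z=P_{k,\nu}v$ is a $k$-beam with potential $B$ and source
$$f=\chi T_{B-A(k)}z+\sum_{l\le k}\chi[T_{A^l},P_{k,\nu}]v-\sum_{l>k}P_{k,\nu}T_{A^l}v-\sum_lP_{k,\nu}U^lv.$$
We claim that
$$|f|\lesssim K_k*\Big(W_k^2\langle v_k\rangle_k+\sum_{j,l}2^{-(M+1)(k-\max(j,l))_+}\,g_lH_l\langle v_j\rangle_j\Big). \tag{5.7}$$
For the first term of $f$, let the derivative fall on $z$ or on $\chi$, and use (5.6). In the other terms, substitute $v=\sum_jv_j$, write $T_A=2A\cdot\nabla+\operatorname{div}A$, and apply Lemma 6. Put $m=\max(j,k)$. There are three cases.

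- If $l\ge m$, the derivative on $v_j$ costs $2^j\le2^l$, and the bound is immediate.
- If $l<m$ and $|j-k|>3$, the contribution is $-P_{k,\nu}(T_{A^l}+U^l)v_j$. By Fourier support we may apply $P_{>m-5}$ to the coefficients. This gains $2^{-p(m-l)}$ for every $p$.
- If $l<m$ and $|j-k|\le3$, only the term $[A^l,P_{k,\nu}]\cdot\nabla v_j$ with $l\le k$ needs comment. The kernel of the commutator gains $2^{-k}$ and replaces $A^l$ by $\nabla A^l$. By (2.3), the term is $O(g_lH_l\langle v_j\rangle_j)$.

This proves (5.7).

For any four integers $i,j,k,l$,
$$(g_l+h_l)(g_i+h_i)\lesssim2^{-\operatorname{diam}\{i,j,k,l\}/4}\,W_jW_k. \tag{5.8}$$
Indeed, $g_l+h_l\lesssim2^{-|l-j|/4}W_j$, and the larger of $|l-j|+|i-k|$ and $|l-k|+|i-j|$ is at least the diameter. Since $1/4-2\delta>1/5$, (4.2) and (5.8) give
$$\sum_lg_lH_l\lesssim2^{-|j-k|/5}W_jW_k,\qquad\sum_jH_lh_j\lesssim2^{-|l-k|/5}W_lW_k. \tag{5.9}$$
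The first inequality shows that $|f|\lesssim K_k*(W_kF_k)$ with
$$F_k=\sum_j2^{-|j-k|/5}W_j\langle v_j\rangle_j. \tag{5.10}$$

When $v=\psi_\beta$, we have $\langle v_j\rangle_j\le h_j$. In (5.7), use the first inequality of (5.9) for $j\ge l$ and the second for $j<l$. This shows that we may instead take
$$F_k=\sum_j2^{-(M+1)(k-j)_+-|j-k|/5}\,W_j(g_j+h_j).$$
For this choice and any admissible $b$,
$$\|F_k\|_{L^2_{t,x}}\lesssim\epsilon\,\mathcal N_b\,b_k. \tag{5.11}$$

**Step 3: bilinear and $L^4$ bounds.** For any $z$ and any $F\ge0$,
$$\iint|z|\,K_k*(W_kF)\le\|W_k\langle z\rangle_k\|_{L^2_{t,x}}\|F\|_{L^2_{t,x}}. \tag{5.12}$$
Combine this with (5.4), and with (5.11) for $b_k=2^{-k\gamma}$. We obtain
$$\mathfrak m(P_{l,\nu}\psi_\beta)\lesssim\epsilon2^{-l\gamma}\quad\text{for every }l. \tag{5.13}$$

Let $z$ be any $k$-beam. For $|l-k|\ge C_0$, apply Lemma 4(c) in the appropriate order. With (5.13), it gives
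$$\|h_l\langle z\rangle_k\|_{L^2_{t,x}}\lesssim\epsilon2^{-|k-l|/2}\,\mathfrak m(z).$$
For $|l-k|<C_0$, use Hölder's inequality and $\|h_l\|_{L^4_{t,x}}^2\lesssim\|W_lh_l\|_{L^2_{t,x}}\lesssim\epsilon^22^{-l\gamma}$. Summing with the weights $2^{|k-l|/4}$ yields
$$\|\langle z\rangle_k\|_{X_k}\lesssim\mathfrak m(z)+2^{-k\gamma/2}\|z\|_{L^4_{t,x}}. \tag{5.14}$$

Next we verify (3.4). Let $i\le k-C_0$, $l\le k$ and $m=\min(i,l)$. By Lemma 4(b), (5.13) and averaging over translates, there is $\mu_{li}\in\mathcal M_k$ with
$$\|\langle h_i\rangle_l^2\|_{L^1(x\cdot\omega=r)}\lesssim\epsilon^22^{-i(d-2)}\mu_{li}(t,r).$$
By (2.2) and (2.3), the $L^\infty$ norm on this hyperplane is at most $C2^{m(d-1)}$ times the $L^1$ norm. Interpolating, and using $m\le i$,
$$\|\langle h_i\rangle_l^2\|_{L^\infty(x\cdot\omega=r)}+2^{l/2}\|\langle h_i\rangle_l^2\|_{L^{2d-2}(x\cdot\omega=r)}\lesssim\epsilon^22^{(l+m)/2}\mu_{li}(t,r).$$
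Since $2^{-l}\lambda_{li}2^{(l+m)/2}\le2^{-|i-l|/4}$, we can sum in $i$. Thus $\alpha_l$ satisfies (3.4) with $C\epsilon^2$ in place of $\eta$. By (5.5), Proposition 5 applies to $B$ when $\epsilon$ is small.

**Step 4: the inhomogeneous estimate.** We show that a $k$-beam $z$ with potential $B$ and source $|f|\le K_k*(W_kF)$ satisfies
$$\|\langle z\rangle_k\|_{X_k}\lesssim\|z(0)\|_2+\epsilon\|F\|_{L^2_{t,x}}. \tag{5.15}$$
Let $\mathcal H\subset L^2$ be the space of functions with Fourier support in the ball of the beam. On $\mathcal H$ the operators $\Delta+\chi T_B\chi$ are bounded and self-adjoint, so they generate a unitary propagator $\mathcal S(t,t')$. By Proposition 5 and (5.14), for $z_0\in\mathcal H$,
$$2^{-k\gamma/2}\|\mathcal S(t,0)z_0\|_{L^4_{t,x}}+\epsilon^{-1}\|W_k\langle\mathcal S(t,0)z_0\rangle_k\|_{L^2_{t,x}}\lesssim\|z_0\|_2.$$

Write $f=\theta\cdot K_k*(W_kF)$ with $|\theta|\le1$, and let $P_{\mathcal H}$ be the orthogonal projection onto $\mathcal H$. By duality and (5.12), the linear map
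$$F'\mapsto\int_I\mathcal S(t,t')P_{\mathcal H}\big[\theta\cdot K_k*(W_kF')\big](t')\,dt'$$
has norm $O(\epsilon2^{k\gamma/2})$ from $L^2_{t,x}$ to $L^4_{t,x}$. The Christ–Kiselev lemma and Duhamel's formula give
$$2^{-k\gamma/2}\|z\|_{L^4_{t,x}}\lesssim\|z(0)\|_2+\epsilon\|F\|_{L^2_{t,x}}.$$
By (5.12), we also have
$$\mathfrak m(z)^2\le\|z(0)\|_2^2+2\epsilon\|\langle z\rangle_k\|_{X_k}\|F\|_{L^2_{t,x}}.$$
The $X_k$ norm is finite by (5.1). Inserting both bounds in (5.14) proves (5.15).

**Step 5: conclusion.** For (a), Lemma 7 gives $\|h_k(0)\|_2\lesssim b_k$. Apply (5.15) to each $P_{k,\nu}\psi_\beta$ and use (5.11). This gives $\mathcal N_b\lesssim1+\epsilon^2\mathcal N_b$. Then (a) follows from (5.2).

For (b), let $c_k=\|\langle v_k\rangle_k\|_{X_k}$. This sequence is bounded by (5.1): use $\|v_k\|_2\lesssim2^{-k}\|v\|_{H^1}$ for $k\ge0$, and $\|\langle v_k\rangle_k\|_\infty\lesssim2^{kd/2}\|v\|_2$ for $k<0$. By (5.10) and (5.15),
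$$c_k\lesssim\|v_k(0)\|_2+\epsilon^2\sum_j2^{-|j-k|/5}c_j.$$
Now apply (2.4).

For (c), note that every nondecreasing Lipschitz function $a(r)$ with values in $[0,1]$ is a $k$-front for all $k$. So Lemma 4(a) and (5.13) give $\|h_k\|_{L^2(I\times D)}\lesssim\epsilon2^{-k(d-1)/2}$. Lemma 7 transfers this bound to $g_k\gtrsim|\nabla P_k\phi|$. ∎

## 6. Proof of Theorem 1

**Global existence.** Fix $\epsilon$ as in Proposition 8, and let $0<\|\phi_0\|_*\le\epsilon'$ with $\epsilon'\ll\epsilon$. Both quantities in (5.3) are continuous in $T$ throughout the lifespan. For the second, this holds because $\sup_k2^{k\gamma}\|W_kg_k\|_{L^\infty L^2}<\infty$ by (5.1). In particular, (5.3) holds for small $T$.

Whenever (5.3) holds, apply Proposition 8(a) with $b_k=\epsilon'2^{-k\gamma}$. It improves the two bounds to $C\epsilon'\le\epsilon/2$ and $C\epsilon\epsilon'\le\epsilon^2/2$. Hence (5.3) holds throughout the lifespan.

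For $1\le\sigma\le M$, the sequence
$$b_k=2^{-k(\sigma-1)}\sum_j2^{-|j-k|/10}2^{j\sigma}\|P_j\phi_0\|_2$$
is admissible, so Proposition 8(a) gives (1.3). Moreover $\|\partial_t\phi\|_2\le\|\Delta\phi\|_2$. Thus $\|\phi(t)-Q\|_{H^M}$ stays bounded on bounded intervals. By the local theory, the solution is global.

**An elementary difference bound.** Let $\phi,\phi'$ be solutions with three bounded spatial derivatives, and suppose $z=\phi-\phi'\in L^\infty(I;H^3)$. Then
$$\partial_tz=\mathcal J(\phi)\Delta z+\big(\mathcal J(\phi)-\mathcal J(\phi')\big)\Delta\phi'. \tag{6.1}$$
Pair this with $z-\Delta z$. The term $(\mathcal J\Delta z,\Delta z)$ vanishes by antisymmetry. After integration by parts, the other terms are $O(\|z\|_{H^1}^2)$. Therefore
$$\|z(t)\|_{H^1}\le e^{C't}\|z(0)\|_{H^1}, \tag{6.2}$$
where $C'$ depends on the $C^3$ bounds.

**Paths of data.** Let $\theta\mapsto\phi_0^\theta\in H_Q^\infty$ be $C^1$ in $H^1$ and bounded in $Q+H^M$, with $\|\phi_0^\theta\|_*\le\epsilon'$. By (6.1) and (6.2), the difference quotients of the solutions in $\theta$ are bounded in $L^\infty(I;H^1)\cap\operatorname{Lip}(I;H^{-1})$. By interpolation, $\phi^\theta$ depends continuously on $\theta$ in $L^\infty(I;C_b^2)$.

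It follows that each weak limit $V$ of the difference quotients is tangent to $N$ and solves the linearization of (1.1), with $V(0)=\partial_\theta\phi_0^\theta$. Proposition 8(b) gives $\|V(t)\|_2\lesssim\|\partial_\theta\phi_0^\theta\|_2$. For fixed $t$, the map $\theta\mapsto\phi^\theta(t)-Q$ is locally Lipschitz into $L^2$, and so is differentiable almost everywhere. Integrating,
$$\sup_t\|\phi^{\theta_1}(t)-\phi^{\theta_0}(t)\|_2\lesssim\int_{\theta_0}^{\theta_1}\|\partial_\theta\phi_0^\theta\|_2\,d\theta. \tag{6.3}$$

**Proof of (1.4).** Let $\phi_0\ne\phi_0'$ lie in $H_Q^\infty$ and have norms at most $\epsilon_0\ll\epsilon'$. Choose $s$ with $2^{sd/2}\|\phi_0-\phi_0'\|_2=\epsilon_0$. Join the data by the three paths
$$\Pi(P_{\le\theta}\phi_0),\qquad\Pi(P_{\le\theta}\phi_0')\qquad(s\le\theta<\infty),$$
$$\Pi\big(P_{\le s}((1-\theta)\phi_0+\theta\phi_0')\big)\qquad(0\le\theta\le1).$$
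They take values in $N$, by (2.5) and the bound $\|P_{\le s}(\phi_0-\phi_0')\|_\infty\lesssim\epsilon_0$. By (2.7), they are bounded in $Q+H^M$ and have $\|\cdot\|_*\lesssim\epsilon_0$. Their total length in $L^2$ is at most
$$C\int_s^\infty\epsilon_02^{-\theta d/2}\,d\theta+C\|\phi_0-\phi_0'\|_2\lesssim\|\phi_0-\phi_0'\|_2.$$
Apply (6.3), and use (6.2) to pass to the endpoints $\theta=\infty$. This proves (1.4). ∎

## 7. Proofs of Theorem 2 and Corollary 3

Choose $\epsilon_2\ll\epsilon_1\ll\epsilon_0$.

**Uniqueness in (a).** A regular solution has four bounded spatial derivatives, and $P_{>0}\phi\in L^\infty H^3$. Let $z$ be the difference of two regular solutions with the same data, and put $\varrho_L=(1+|x|/L)^{-d}$ for $L\ge1$.

We have $\|\varrho_L\Delta P_{\le0}z\|_2\lesssim\|\varrho_Lz\|_2$, uniformly in $L$. So (6.1) gives
$$\|\varrho_Lz(t)\|_2\le C'\int_0^t\big(1+\|\varrho_Lz(t')\|_2\big)\,dt',$$
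with $C'$ independent of $L$. Apply Gronwall's inequality and let $L\to\infty$. Then $z\in L^\infty(I;L^2)$, and hence $z\in L^\infty(I;H^3)$. By (6.2), $z=0$.

**Existence in (a).** Let $j_0\le0$, $L=2^{-j_0}$ and $Q_L=\Pi(P_{\le j_0}\phi_0(0))$. Regarding $\varphi$ as a function of the radius, set $\chi_j(x)=\varphi(2^j(|x|-L)_+)$ for $j\ge j_0$. Then $|\nabla^p\chi_j|\lesssim_p2^{pj}$. Define
$$f_L=Q_L+\chi_{j_0}(P_{\le j_0}\phi_0-Q_L)+\sum_{j>j_0}\chi_jP_j\phi_0.$$
This equals $\phi_0$ for $|x|\le L$ and $Q_L$ for $|x|\ge3L$. At every other point it is a convex combination of two consecutive members of the list
$$Q_L,\quad P_{\le j_0}\phi_0,\quad P_{\le j_0+1}\phi_0,\quad\dots$$
On $|x|\le3L$, consecutive members differ by $O(\|\phi_0\|_*)$. So $f_L$ stays close to $N$, by (2.5). By (2.6) and (2.7), $\Pi(f_L)\in H^\infty_{Q_L}$ and
$$\|\Pi(f_L)\|_{\dot B^\sigma_{2,\infty}}\lesssim_\sigma\|\phi_0\|_{\dot B^\sigma_{2,\infty}}+L^{d/2-\sigma}\|\phi_0\|_*\qquad(\sigma\ge d/2).$$

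Theorem 1 gives global solutions with these data, bounded in $\dot B^M_{2,\infty}$ uniformly in $L$. They are therefore bounded in $C_b^4$, with time derivatives bounded in $C_b^2$. By the Arzelà–Ascoli theorem, a subsequence converges locally to a regular solution with data $\phi_0$. By Fatou's lemma, this solution inherits Proposition 8(c) and the bound $\sup_t\|\phi(t)\|_*\lesssim\|\phi_0\|_*$.

Regular solutions also satisfy (1.4). Suppose $\phi_0-\phi_0'\in L^2$. Then $P_{\le j_0}(\phi_0-\phi_0')\to0$ uniformly, so for large $L$ we may use the same point $Q_L$ for both data. With this choice,
$$|f_L-f_L'|\le\sup_j|P_{\le j}(\phi_0-\phi_0')|.$$
The Hardy–Littlewood maximal inequality gives $\|f_L-f_L'\|_2\lesssim\|\phi_0-\phi_0'\|_2$. Apply (1.4) to the approximations and pass to the limit.

**Parts (b) and (c).** By (2.5) and (2.7), the data $\Pi(P_{\le s}\phi_0)$ are regular, with norms at most $C\|\phi_0\|_*\le\epsilon_1$. They satisfy
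$$\|\Pi(P_{\le s}\phi_0)-\phi_0\|_2\lesssim2^{-sd/2}\|\phi_0\|_*.$$
Estimate (1.4) for regular solutions now proves (b). The Besov bound, (1.4) and Proposition 8(c) all pass to the limit.

By Proposition 8(c), $\nabla P_{>k}\phi^j\to0$ in $L^2_{\rm loc}(\mathbb R^{1+d})$ as $k\to\infty$, uniformly in $j$. For fixed $k$, the functions $\nabla P_{\le k}\phi^j$ converge by (b). Thus $\nabla\phi^j\to\nabla\phi$ strongly in $L^2_{\rm loc}$, and we may pass to the limit in (1.5).

**Part (d).** If $\phi_0\in Q+H^\sigma$, then $\Pi(P_{\le k}\phi_0)\in H_Q^\infty$. These data converge to $\phi_0$ in $H^\sigma$, by (2.6) applied to the tail of the telescoping sum used for (2.7).

Now take any sequence of data as in Theorem 1 that converges in $Q+H^\sigma$. By (1.3), the high-frequency $H^\sigma$ tails of the solutions are small, uniformly in time and along the sequence. By (1.4), the low frequencies converge. So the solutions converge in $Q+C_b(\mathbb R;H^\sigma)$. A diagonal argument gives (d). ∎

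**Proof of Corollary 3.** Let $f$ be close to the constant $Q$. Split
$$\phi_0-Q=\varphi\,(\phi_0-Q)+(1-\varphi)(\phi_0-Q).$$
The first term, and the derivatives of order $d$ of the second, have $L^2$ norms $O(\|f-Q\|_{C^d})$. Hence $\|P_0\phi_0\|_2\lesssim\|f-Q\|_{C^d}$.

By homogeneity, $2^{kd/2}\|P_k\phi_0\|_2$ is independent of $k$. So $\|\phi_0\|_*\le\epsilon_2$, and the $\dot H^{d/2}$ norm is infinite unless $\phi_0$ is constant.

Let $\phi^s$ be the regular solution with data $\Pi(P_{\le s}\phi_0)$. Homogeneity of $\phi_0$ and uniqueness in Theorem 2(a) give
$$\phi^s(\lambda^2t,\lambda x)=\phi^{s+\log_2\lambda}(t,x).$$
Let $s\to\infty$. ∎
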